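\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\amax}{argmax}
\DeclareMathOperator{\St}{St}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\K{{\mathbb K}}
\def\E{{\mathbb E}}

\title{Systolic volume, volume entropy, and the number of simplices in a cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

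\begin{document}

\maketitle

\begin{abstract}
We prove that an $n$-dimensional homology class of a group with systolic volume $\sigma$ is represented by a simplicial cycle with at most $C_n\,\sigma\log^n(2+\sigma)$ simplices. This is optimal up to the constant for every $n\geq 2$. In Gromov's estimate from 1983 the factor $\exp(C_n\sqrt{\log\sigma})$ stood in place of $\log^n\sigma$. The same bound follows for the Betti numbers of an aspherical manifold and, with $n=2$, holds for the number of triangles needed to realize a group of given systolic area.

We also prove that the integral foliated simplicial volume of a closed oriented aspherical Riemannian $n$-manifold $M$ is at most $\Ent(M)^n\vol(M)$, where $\Ent$ is the volume entropy. In particular, if the minimal volume entropy of $M$ is zero, then so are its Euler characteristic, its $L^2$-Betti numbers, and the growth rates of its homology in towers of covers.

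Both results are obtained by perturbing a map to a nerve with a random coboundary and counting the simplices that survive.
\end{abstract}

\section{Main results}

A \emph{Riemannian polyhedron} is a locally finite simplicial complex whose simplices carry Riemannian metrics agreeing on common faces. We give it the length metric. Let $\Gamma$ be a finitely presented group and $B\Gamma$ its classifying space. For a map $f\colon X\to B\Gamma$ of a finite Riemannian polyhedron, the \emph{systole} $\sys(X,f)$ is the infimum of the lengths of the loops in $X$ whose images are not contractible. Throughout, $n\geq 2$, and $C_n$ denotes positive constants that depend only on $n$.

The size of a homology class can be measured either metrically or combinatorially.

\begin{definition}[Systolic volume]
A \emph{geometric cycle} for a nonzero class $a\in H_n(\Gamma;\Z)$ is a closed connected oriented $n$-dimensional pseudomanifold $X$, with the structure of a Riemannian polyhedron and a map $f\colon X\to B\Gamma$ such that $f_*[X]=a$. The \emph{systolic volume} $\sigma(a)$ is the infimum of $\vol(X)/\sys(X,f)^n$ over the geometric cycles for $a$.
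\end{definition}

\begin{definition}[Simplicial height]
The \emph{height} $h(a)$ is the least value of $|z|_1$, the sum of the absolute values of the coefficients, over integral simplicial cycles $z$ in finite simplicial complexes $K$ admitting a map $g\colon K\to B\Gamma$ with $g_*[z]=a$.
\end{definition}

One can instead count all the simplices of $K$ and ignore the coefficients of $z$. The resulting number $h_0(a)$ is at most $2^{n+1}h(a)$. One can also allow singular cycles with real coefficients, which gives the \emph{simplicial volume} $\|a\|\leq h(a)$.

It is easy to see that $\sigma(a)\leq C_nh(a)$. In the opposite direction Gromov \cite[Section 6.4]{gromov1983}, see also \cite[Section 3.C]{gromov1996}, proved two estimates. With $\sigma=\sigma(a)$, they are
\begin{equation}
\label{equation:gromov}
h_0(a)\leq C_n\,\sigma\exp\Bigl(C_n\sqrt{\log(2+\sigma)}\Bigr)
\qquad\text{and}\qquad
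\|a\|\leq C_n\,\sigma\log^n(2+\sigma).
\end{equation}
The second one is sharp, but its proof averages over simplices with real weights and does not produce a small complex. So the systolic bounds for Betti numbers and torsion have had to use the first one, see \cite{gromov1983,bb2015}. This leaves the problem of whether the factor $\log^n\sigma$ also suffices for the number of simplices. To our knowledge, the order of growth in the first estimate has not been improved since 1983.

We solve this problem in a form that contains both estimates \eqref{equation:gromov}.

\begin{theorem}
\label{theorem:height}
Every nonzero class $a\in H_n(\Gamma;\Z)$ satisfies
\[
h(a)\leq C_n\,\sigma(a)\log^n\bigl(2+\sigma(a)\bigr).
\]
\end{theorem}

Avvakumov and Karasev \cite{ak2025} observed that the number of simplices in a cycle is at least the tensor rank of the cup product evaluated on it. Here the \emph{tensor rank} of a multilinear form is the least number of products of linear functionals that sum to it. Their observation turns Theorem~\ref{theorem:height} into a statement about cohomology.

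\begin{corollary}
\label{corollary:betti}
Let $\K$ be a field.
\begin{enumerate}
\item For nonzero $a\in H_n(\Gamma;\Z)$ and $d_1+\dots+d_r=n$, the form $\langle\alpha_1\smile\dots\smile\alpha_r,a\rangle$ in the variables $\alpha_i\in H^{d_i}(\Gamma;\K)$ has tensor rank at most $C_n\,\sigma(a)\log^n(2+\sigma(a))$.
\item If $M$ is a closed oriented aspherical Riemannian $n$-manifold and $\sigma=\vol(M)/\sys(M)^n$, then for every $k$
\[
b_k(M;\K)+\log|\tors H_k(M;\Z)|\leq C_n\,\sigma\log^n(2+\sigma).
\]
\end{enumerate}
\end{corollary}

There is a parallel problem for groups. The \emph{systolic area} $\sigma(G)$ of a nontrivial finitely presented group $G$ is the infimum of $\operatorname{area}/\sys^2$ over finite $2$-dimensional Riemannian polyhedra with fundamental group $G$. Its \emph{simplicial complexity} $\kappa(G)$ is the least number of triangles in a finite $2$-dimensional simplicial complex with fundamental group $G$. Gromov \cite{gromov1996} asked how many groups have systolic area at most $T$. Free factors isomorphic to $\Z$ cost no area, so one excludes them. After a first answer by Rudyak and Sabourau \cite{rs2008}, Babenko, Balacheff, and Bulteau \cite{bbb2019} bounded $\kappa(G)$ by $\sigma(G)$ with the same loss as in the first estimate \eqref{equation:gromov}. They deduced that the number of such groups is at most $\exp\bigl(CT\exp(C\sqrt{\log T})\bigr)$.

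\begin{theorem}
\label{theorem:groups}
There is an absolute constant $C$ such that every nontrivial finitely presented group $G$ without a free factor $\Z$ satisfies
\[
\kappa(G)\leq C\,\sigma(G)\log^2\bigl(2+\sigma(G)\bigr).
\]
For $T\geq 2$ there are at most $\exp(CT\log^3T)$ isomorphism classes of such groups with $\sigma(G)\leq T$.
\end{theorem}

The method also applies in the universal cover $\widetilde M$ of a closed Riemannian manifold $M$. The role of $\log\sigma$ is then played by the \emph{volume entropy}
\[
\Ent(M)=\lim_{R\to\infty}\frac{\log\vol B_{\widetilde M}(x,R)}{R}.
\]
The infimum of $\Ent(M)\vol(M)^{1/n}$ over all metrics is the \emph{minimal volume entropy}. To state the result we need two integral versions of the simplicial volume.

\begin{definition}[Integral and integral foliated simplicial volume, see \cite{schmidt2005,flps2016}]
Let $M$ be a closed connected oriented $n$-manifold and $\Gamma=\pi_1(M)$. We write $\|M\|_\Z$ for the least $\ell^1$-norm of an integral singular cycle representing $[M]$. Given a measure preserving action of $\Gamma$ on a standard probability space $\Omega$, consider the cycles
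\[
\sum_j u_j\otimes\tau_j\in L^\infty(\Omega;\Z)\otimes_{\Z\Gamma}C_n^{\rm sing}(\widetilde M;\Z)
\]
that are homologous to a fundamental cycle with constant coefficients. The infimum of $\sum_j\int_\Omega|u_j|$ over all such actions and cycles is the \emph{integral foliated simplicial volume} $\|M\|_{\mathcal F}$.
\end{definition}

Gromov \cite{gromov1982} proved that $\|M\|\leq C_n\Ent(M)^n\vol(M)$, see also \cite{bcg1991}. Unlike $\|M\|$, the larger number $\|M\|_{\mathcal F}$ is known to control $L^2$-Betti numbers \cite{schmidt2005,loeh2020}:
\begin{equation}
\label{equation:schmidt}
\sum_k b_k^{(2)}(\widetilde M)\leq 2^{n+1}\|M\|_{\mathcal F}.
\end{equation}
For aspherical $M$, Sauer bounded the $L^2$-Betti numbers by the volume under a lower bound on the Ricci curvature \cite{sauer2009}. He and Braun bounded homology growth and $L^2$-Betti numbers by the volume under an upper bound on the volumes of unit balls in $\widetilde M$ \cite{sauer2016,bs2021}. We know of no earlier bound for these invariants in terms of the entropy.

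A \emph{tower} will mean a sequence of covers $M_i=\widetilde M/\Gamma_i$, where $\Gamma_1\supset\Gamma_2\supset\cdots$ are normal subgroups of finite index in $\Gamma$ with trivial intersection.

\begin{theorem}
\label{theorem:entropy}
Let $M$ be a closed oriented aspherical Riemannian $n$-manifold. Then
\[
\|M\|_{\mathcal F}\leq\Ent(M)^n\vol(M),
\]
and for every tower of covers
\[
\limsup_{i\to\infty}\frac{\|M_i\|_\Z}{[\Gamma:\Gamma_i]}\leq\Ent(M)^n\vol(M).
\]
\end{theorem}

\begin{corollary}
\label{corollary:entropy}
For $M$ as above,
\[
|\chi(M)|\leq\sum_k b_k^{(2)}(\widetilde M)\leq 2^{n+1}\Ent(M)^n\vol(M).
\]
For every tower of covers, every field $\K$, and every $k$,
\[
\limsup_{i\to\infty}\frac{b_k(M_i;\K)+\log|\tors H_k(M_i;\Z)|}{[\Gamma:\Gamma_i]}\leq C_n\Ent(M)^n\vol(M).
\]
All these quantities vanish if the minimal volume entropy of $M$ is zero.
\end{corollary}

\begin{remark}
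Gromov \cite{gromov1993} asked whether a closed aspherical manifold with $\|M\|=0$ must have $\chi(M)=0$. Corollary~\ref{corollary:entropy} gives this conclusion under the stronger assumption of zero minimal volume entropy. It does not answer the question for the simplicial volume itself.
\end{remark}

In Section~\ref{section:examples} we check on congruence covers of hyperbolic manifolds that Theorem~\ref{theorem:height} and the first inequality of Theorem~\ref{theorem:groups} are optimal up to the constants. For even $n$ the same is true of the bound on Betti numbers in Corollary~\ref{corollary:betti}. We do not know whether the count of groups in Theorem~\ref{theorem:groups} is optimal.

\subsection*{Acknowledgments}
The tensor rank argument in Lemma~\ref{lemma:rank} is due to Avvakumov and Karasev \cite{ak2025}. They also add random coboundaries to cocycles and use the product formula for the cup product to find the probability that a given simplex contributes. Some simplex contributes in every outcome, so the complex is large. Our first moment argument is similar but runs in the opposite direction: in some outcome few simplices contribute, and these still carry the class.

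Several other ingredients are borrowed. The exponentially decaying weights come from Gromov's smoothing technique \cite{gromov1982,gromov1983}. Exponential random variables are a standard tool for partitioning simplices and graphs \cite{bns2018,mpx2013}. The proof of Lemma~\ref{lemma:count} is modeled on the classical count of vertices of a Poisson--Voronoi tessellation \cite{moller1989}. Poisson--Voronoi tessellations of low intensity were applied to Cheeger constants in \cite{bcp2022} and to cost and homology growth in \cite{fmw2023}.

\section{Proofs}

The usual way to replace a space by a small complex is to map it to the nerve of a cover. A cover by balls may have large multiplicity, and then its nerve has too many simplices. We show that a map to a simplex of any dimension can be pushed to the $n$-skeleton at a price that does not depend on that dimension.

For a countable set $S$, let $\Delta^S$ be the complex of all finite nonempty subsets of $S$, and let $C_*(\Delta^S)$ be its oriented chain complex. A point $y\in\Delta^S$ is a finitely supported probability vector. We write $\amax(y)\subset S$ for the set of positions of its largest coordinate. For a subcomplex $L\subset\Delta^S$, consider the open set
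\[
O(L)=\{y\in\Delta^S : \amax(y)\text{ is a face of }L\}.
\]

\begin{lemma}
\label{lemma:retraction}
There is a deformation retraction of $O(L)$ onto $L$ during which $\amax(y)$ does not change.
\end{lemma}

\begin{proof}
In the barycentric subdivision, $y$ is a convex combination with positive coefficients of the barycenters of faces $F_1\subsetneq\dots\subsetneq F_m$, and $F_1=\amax(y)$. Let the coefficients of the faces $F_j\notin L$ decrease linearly to zero, and keep the sum of all coefficients equal to $1$ by rescaling. For $y\in O(L)$ the coefficient of $F_1$ stays positive. So this homotopy is continuous, preserves $\amax(y)$, fixes $L$, and ends in $L$.
\end{proof}

\begin{definition}[Weights and ties]
Let $X$ be a Riemannian polyhedron. A \emph{system of weights} is a family of functions $p_s\colon X\to[0,\infty)$, $s\in S$, that are Lipschitz on each simplex and satisfy two conditions. For each simplex $\tau$ the set $S_\tau=\{s : p_s|_\tau\not\equiv0\}$ is finite, and $w=\sum_sp_s$ is positive everywhere.

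For $E\in(0,\infty)^S$, let $\Phi_E\colon X\to\Delta^S$ send $x$ to the probability vector proportional to $(p_s(x)/E_s)_{s\in S}$, and put
\[
W(x)=\amax\Phi_E(x).
\]
A \emph{tie} in a closed $k$-simplex $\tau$ is a point $x\in\tau$ with $|W(x)|\geq k+1$. The number of ties in $\tau$ is denoted by $\nu(\tau)$.
\end{definition}

For a fixed $x$, the numbers $\log(p_t(x)/p_s(x))$ form a $1$-cocycle on the face of $\Delta^S$ where the weights are positive. Dividing the weights by $E$ changes this cocycle by the coboundary of the $0$-cochain $-\log E$. We are going to choose this cochain at random.

Given a $k$-simplex $\tau$ and a set $F\subset S$ of size $k+1$, let $J_F(x)$ be the absolute value of the determinant with rows $(p_s(x),dp_s(x))$, $s\in F$. The differentials are taken along $\tau$ and written in an orthonormal frame. By Rademacher's theorem, $J_F$ is defined almost everywhere on $\tau$.

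\begin{lemma}
\label{lemma:count}
Let $E$ be random. Assume that for each simplex $\tau$ the variables $E_s$, $s\in S_\tau$, are independent and have density $e^{-t}$ on $(0,\infty)$. Then every $k$-simplex $\tau$ satisfies
\begin{equation}
\label{equation:count}
\E\,\nu(\tau)\leq\int_\tau\left(\frac{\sum_s|dp_s|}{w}\right)^kd\vol_k .
\end{equation}
Almost surely, the following holds for every $k$ and every $k$-simplex $\tau$:
\begin{enumerate}
\item $|W(x)|\leq k+1$ for all $x\in\tau$;
\item the ties in $\tau$ are finitely many and lie in its interior, and at each tie $x$ the functions $p_s|_\tau$, $s\in W(x)$, are differentiable and $J_{W(x)}(x)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a $k$-simplex $\tau$. For $F\subset S_\tau$, let $Q_F\subset\tau$ be the set where all $p_s$, $s\in F$, are positive. Consider the locally Lipschitz map
\[
\Psi_F\colon Q_F\times(0,\infty)\to(0,\infty)^F,\qquad\Psi_F(x,t)=(t\,p_s(x))_{s\in F}.
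\]
We have $F\subset W(x)$ if and only if $x\in Q_F$ and there is $t>0$, necessarily unique, with
\begin{equation}
\label{equation:tie}
\Psi_F(x,t)=(E_s)_{s\in F}\qquad\text{and}\qquad E_u\geq t\,p_u(x)\ \text{ for all }u\in S_\tau\setminus F.
\end{equation}
If $|F|=k+2$, the image of $\Psi_F$ has measure zero, because its domain has dimension $k+1$. This proves (1). By (1) for the proper faces of $\tau$, there are almost surely no ties on $\partial\tau$.

Now let $|F|=k+1$. The Jacobian of $\Psi_F$ is $t^kJ_F(x)$. For fixed $(x,t)$, the inequalities in \eqref{equation:tie} hold with probability $\prod_{u\notin F}e^{-tp_u(x)}$, and they are independent of $(E_s)_{s\in F}$. The density of $(E_s)_{s\in F}$ at $\Psi_F(x,t)$ is $\prod_{s\in F}e^{-tp_s(x)}$. These two products multiply to $e^{-tw(x)}$. So the area formula \cite[3.2.5]{federer1969} gives
\[
\E\,\#\{x\in\tau : F\subset W(x)\}=\int_{Q_F}\int_0^\infty t^kJ_F(x)\,e^{-tw(x)}\,dt\,d\vol_k(x)=k!\int_{Q_F}\frac{J_F}{w^{k+1}}\,d\vol_k .
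\]
Expand the determinant along its first column and apply Hadamard's inequality to the minors. Summing over all $F$ of size $k+1$, we get
\[
\sum_FJ_F\leq\sum_F\sum_{s\in F}p_s\prod_{u\in F\setminus\{s\}}|dp_u|\leq w\cdot\frac1{k!}\Bigl(\sum_u|dp_u|\Bigr)^k .
\]
This proves \eqref{equation:count}. Its right hand side is finite, so $\nu(\tau)$ is almost surely finite.

Finally, consider the set of pairs $(x,t)$ for which $J_F(x)$ is undefined or zero. By the area formula, its image under $\Psi_F$ has measure zero. This completes the proof of (2). There are only countably many pairs $(\tau,F)$, so almost surely none of the exceptional events occurs.
\end{proof}

We call $E$ \emph{generic} if it satisfies (1) and (2) of Lemma~\ref{lemma:count}.

Let $Y_k=O((\Delta^S)^{(k)})$ be the set of points whose largest coordinate occurs at most $k+1$ times, and let $Y_{-1}=\emptyset$. By Lemma~\ref{lemma:retraction}, the inclusions of the skeleta induce isomorphisms
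\[
C_k(\Delta^S)\cong H_k(Y_k,Y_{k-1}),
\]
which commute with the boundary operators. For generic $E$ we have $\Phi_E(X^{(k)})\subset Y_k$ for all $k$. Hence $\Phi_E$ induces a chain map
\[
D_E\colon C_k(X)=H_k(X^{(k)},X^{(k-1)})\longrightarrow H_k(Y_k,Y_{k-1})=C_k(\Delta^S).
\]
It sends vertices to vertices, so it preserves the augmentation.

\begin{lemma}
\label{lemma:chain}
For generic $E$ and every oriented $k$-simplex $\tau$,
\[
D_E(\tau)=\sum_{x\text{ a tie in }\tau}\pm W(x).
\]
In particular, $|D_E(\tau)|_1\leq\nu(\tau)$.
\end{lemma}

\begin{proof}
The case $k=0$ is clear, so let $k\geq1$. Fix a face $F=\{s_0,\dots,s_k\}$ of $\Delta^S$. The set $Z=\{y:\amax(y)=F\}$ is closed in $Y_k$ and disjoint from $Y_{k-1}$. It has an open neighborhood $U\subset Y_k$, consisting of the points whose coordinates in $F$ are positive and exceed all the other coordinates. The map
\[
\psi\colon U\to\R^k,\qquad\psi(y)=\bigl(\log(y_{s_i}/y_{s_0})\bigr)_{i=1}^k,
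\]
has $Z$ as its zero set. Using excision, we obtain a homomorphism
\[
H_k(Y_k,Y_{k-1})\to H_k(Y_k,Y_k\setminus Z)\cong H_k(U,U\setminus Z)\xrightarrow{\ \psi_*\ }H_k(\R^k,\R^k\setminus\{0\})=\Z .
\]
The face $F$ meets $Z$ only in its barycenter, and $\psi$ maps the interior of $F$ homeomorphically onto $\R^k$. The other $k$-faces miss $Z$. So, up to sign, this homomorphism takes the coefficient of $F$ in a chain.

It follows that the coefficient of $F$ in $D_E(\tau)$ is, up to sign, the sum of the local degrees of $\psi\circ\Phi_E|_\tau$ at the ties $x$ with $W(x)=F$. The coordinates of this map are $\log(p_{s_i}/p_{s_0})$ plus constants. At such a tie it is differentiable, and its Jacobian has absolute value $J_F(x)/\prod_{s\in F}p_s(x)\neq0$. Hence each local degree is $\pm1$.
\end{proof}

We first apply these lemmas to a polyhedron with a small net. The point of the next proposition is that the size of the net enters only through its logarithm.

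\begin{proposition}
\label{proposition:nerve}
Let $X$ be a finite connected Riemannian polyhedron of dimension $n$, and let $f\colon X\to B\Gamma$ satisfy $\sys(X,f)\geq1$. Suppose that every point of $X$ is within distance $1/20$ of a set $S\subset X$ of $N$ points. Put
\[
m=2\,\bigl(40\log(8N)\bigr)^n\vol(X).
\]
Then there are a finite simplicial complex $K$ and maps $\phi\colon X\to K$ and $g\colon K\to B\Gamma$ such that:
\begin{enumerate}
\item $\dim K\leq n$, and $K$ has at most $m$ simplices of dimension $n$;
\item if $X$ is a closed oriented pseudomanifold, then $\phi_*[X]$ is represented by a simplicial cycle $z$ with $|z|_1\leq m$;
\item $g\circ\phi$ is homotopic to $f$;
\item $K$ is connected and $\phi$ is surjective on fundamental groups.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\lambda=40\log(8N)$ and $p_s(x)=e^{-\lambda d(x,s)}$ for $s\in S$. Then $|dp_s|\leq\lambda p_s$ almost everywhere on each simplex. Take independent $E_s$ with density $e^{-t}$, and let $\nu$ be the total number of ties in the $n$-simplices of $X$. By Lemma~\ref{lemma:count} we have $\E\nu\leq m/2$, so $\nu\leq m$ with probability at least $1/2$.

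Each of the events $E_s<1/(8N)$ and $E_s>8N$ has probability at most $1/(8N)$. So with probability at least $3/4$ none of them occurs. We can therefore fix a generic $E$ with
\[
\nu\leq m\qquad\text{and}\qquad\frac1{8N}\leq E_s\leq8N\quad\text{for all }s\in S.
\]

Consider the closed cells $V_s=\{x:s\in W(x)\}$, which cover $X$. Let $x\in V_s$. Comparing $s$ with a point of $S$ nearest to $x$, we get
\begin{equation}
\label{equation:radius}
d(x,s)\leq\frac1{20}+\frac{2\log(8N)}\lambda=\frac1{10}.
\end{equation}
If $x$ moves by $\delta$ along a shortest path to $s$, then $d(x,s)$ decreases by $\delta$ and every other distance $d(x,t)$ decreases by at most $\delta$. So this path stays in $V_s$. Thus each nonempty cell $V_s$ is path connected and contains $s$.

Let $K\subset\Delta^S$ be the nerve of the cells. Its faces are the nonempty subsets of the sets $W(x)$. By genericity $\dim K\leq n$, and each $n$-face of $K$ equals $W(x)$ for a tie $x$ in an $n$-simplex. This gives (1).

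The map $\Phi_E$ takes values in $O(K)$. Let $\phi\colon X\to K$ be its composition with the retraction from Lemma~\ref{lemma:retraction}. Then $\amax\phi(x)=W(x)$, and so $\phi(V_s)$ lies in the open star $\St(s)$ of the vertex $s$ in $K$.

Since $\dim K\leq n$, the group $H_n(K)$ is the group of simplicial $n$-cycles of $K$. The map $H_n(K)\to H_n(Y_n,Y_{n-1})=C_n(\Delta^S)$ is the inclusion of this group. The maps $\phi$ and $\Phi_E$ are homotopic in $Y_n$, so the cycle $\phi_*[X]$ equals $D_E([X])$. Now Lemma~\ref{lemma:chain} gives (2).

To prove (3), let $P\to X$ be the principal $\Gamma$-bundle classified by $f$. It has trivial monodromy along all loops of length less than $1$. Let $B_s$ be the open ball of radius $1/8$ around $s$, which contains $V_s$ by \eqref{equation:radius}. Choose a point in the fiber over $s$ and transport it along paths of length less than $1/8$. This gives a well-defined continuous section $u_s$ of $P$ over $B_s$.

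If $B_s\cap B_t\neq\emptyset$, then $u_t=u_sc_{st}$ on this intersection for a single element $c_{st}\in\Gamma$. Indeed, the values at two points of the intersection differ by the monodromy along a loop of length less than $1/2$. For each triangle $\{s,t,v\}$ of $K$ the three balls have a common point, so $c_{st}c_{tv}=c_{sv}$. Hence the $c_{st}$ are the transition functions of a principal $\Gamma$-bundle over $K$, relative to the cover by open stars. Let $g\colon K\to B\Gamma$ classify this bundle. The open sets $B_s\cap\phi^{-1}(\St(s))$, for the vertices $s$ of $K$, cover $X$. Relative to this cover, $P$ and the pullback of the new bundle by $\phi$ have the same transition functions. So they are isomorphic, and $g\circ\phi$ is homotopic to $f$.

For (4), note that $K$ is the nerve of a finite closed cover of a connected space, so it is connected. For each vertex $s$ of $K$, join $\phi(s)$ to this vertex inside $\St(s)$. For each edge $\{s,t\}$ of $K$, join the points $s$ and $t$ by a path in $V_s\cup V_t$. The image of this path under $\phi$ lies in the simply connected set $\St(s)\cup\St(t)$. So, extended by the chosen paths at its ends, the image is homotopic to the edge with endpoints fixed. Thus every edge loop of $K$ comes from a loop in $X$.
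\end{proof}

An arbitrary polyhedron of small volume need not have a small net, because it may have long thin parts. The following known result removes them. Part (1) is due to Gromov \cite[Section 6.4]{gromov1983}, with a detailed proof in \cite{bulteau2015}. Part (2) is due to Rudyak and Sabourau \cite{rs2008}, see also \cite{bbb2019}.

\begin{theorem}[Regularization]
\label{theorem:regular}
There are constants $A_n>0$ with the following properties, for every sufficiently small $\epsilon>0$.
\begin{enumerate}
\item Every nonzero $a\in H_n(\Gamma;\Z)$ has a geometric cycle $(X,f)$ with $\sys(X,f)=1$ and $\vol(X)\leq\sigma(a)+\epsilon$, in which all balls of radius $\rho\in[\epsilon,1/2]$ have volume at least $A_n\rho^n$.
\item Every nontrivial finitely presented group $G$ without a free factor $\Z$ is the fundamental group of a finite $2$-dimensional Riemannian polyhedron with systole $1$ and area at most $\sigma(G)+\epsilon$, in which all balls of radius $\rho\in[\epsilon,1/2]$ have area at least $A_2\rho^2$.
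\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{theorem:height}]
Theorem~\ref{theorem:regular}(1) implies in particular that $\sigma=\sigma(a)$ is positive. Apply it with $\epsilon\leq\min(\sigma,1/50)$, so that $\vol(X)\leq2\sigma$. Let $S\subset X$ be a maximal set with pairwise distances at least $1/20$. The balls of radius $1/50$ around its points are disjoint, so
\[
N=|S|\leq 2\cdot50^n\sigma/A_n .
\]
By maximality, Proposition~\ref{proposition:nerve} applies to $S$. It gives a cycle $z$ with $g_*[z]=f_*[X]=a$ and
\[
|z|_1\leq4\sigma\bigl(40\log(8N)\bigr)^n\leq C_n\,\sigma\log^n(2+\sigma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:groups}]
Take $X$ from Theorem~\ref{theorem:regular}(2), let $f\colon X\to BG$ induce an isomorphism on $\pi_1$, and choose $S$ as in the previous proof. Proposition~\ref{proposition:nerve} gives a complex $K$ with at most $C\sigma(G)\log^2(2+\sigma(G))$ triangles. The map $\phi$ is injective on $\pi_1$ by (3) and surjective by (4). So $\pi_1(K)\cong G$, which proves the first claim.

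Let $K'$ be the union of the triangles of $K$. Then $G$ is the free product of a free group and the fundamental groups of the components of $K'$. The free group is trivial by assumption, so $K'$ determines $G$. If $\sigma(G)\leq T$, then $K'$ has at most $\ell=\lceil CT\log^2(2+T)\rceil$ triangles and at most $3\ell$ vertices. Listing the triangles, with repetitions if needed, shows that there are at most $(3\ell)^{3\ell}$ such complexes. After an increase of $C$, this is at most $\exp(CT\log^3T)$.
\end{proof}

Part (1) of the next lemma is the argument of \cite{ak2025}. Part (2) is standard, see for example \cite{flps2016}. We include the proofs for completeness.

\begin{lemma}
\label{lemma:rank}
Let $z$ be an integral singular $n$-cycle in a space $Y$ with $|z|_1\leq m$.
\begin{enumerate}
\item For $d_1+\dots+d_r=n$, the form $\langle\alpha_1\smile\dots\smile\alpha_r,[z]\rangle$ in the variables $\alpha_i\in H^{d_i}(Y;\K)$ has tensor rank at most $m$.
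\item If $Y$ is a closed oriented manifold and $[z]=[Y]$, then $b_k(Y;\K)\leq m$ and $\log|\tors H_k(Y;\Z)|\leq2^{n+1}m\log(n+1)$ for every $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose cocycles representing the classes in $H^{d_i}(Y;\K)$ so that they depend linearly on the class. The value of a cup product on one singular simplex is the product of the values of the factors on $r$ consecutive faces. So each simplex of $z$ contributes one product of linear functionals, which proves (1). For $r=2$ the tensor rank is the rank of a bilinear form. In the setting of (2) this rank is $b_k(Y;\K)$, by Poincar\'e duality.

For the torsion, let $L$ be the $\Delta$-complex formed by the simplices of $z$ and their iterated faces, with its natural map $j\colon L\to Y$. It has at most $2^{n+1}m$ cells. The map $j_*$ on $H_k(\,\cdot\,;\Z)$ has a right inverse, which sends $\alpha\frown[Y]$ to $j^*\alpha\frown[z]$. Hence $\tors H_k(Y;\Z)$ embeds in the torsion of the cokernel of the boundary map $\partial_{k+1}$ of $L$. The order of the latter group divides every nonzero minor of $\partial_{k+1}$ of maximal size. Each column of $\partial_{k+1}$ has norm at most $n+1$, so Hadamard's inequality gives the claim.
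\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:betti}]
After an ordering of the vertices, the cycle from Theorem~\ref{theorem:height} gives a singular cycle in $B\Gamma$ of no larger norm. Apply Lemma~\ref{lemma:rank} to it. In part (2) we take $B\Gamma=M$ and $a=[M]$, and use that $\sigma([M])\leq\vol(M)/\sys(M)^n$.
\end{proof}

For Theorem~\ref{theorem:entropy} we place one weight at each point of an orbit in $\widetilde M$. A single outcome $E$ is not $\Gamma$-invariant, but its distribution is, and this is what the definition of $\|M\|_{\mathcal F}$ needs.

\begin{proof}[Proof of Theorem~\ref{theorem:entropy}]
Take a smooth triangulation of $M$ with ordered vertices and lift it to $X=\widetilde M$. Fix $o\in\widetilde M$ and $\lambda>\Ent(M)$. Put $S=\Gamma$ and, for $R>\operatorname{diam}M$,
\[
p_\gamma(x)=\max\bigl\{e^{-\lambda d(x,\gamma o)}-e^{-\lambda R},\,0\bigr\}.
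\]
This is a $\Gamma$-equivariant system of weights with $w\geq e^{-\lambda\operatorname{diam}M}-e^{-\lambda R}>0$. Let $N(R)$ be the largest number of points of $\Gamma o$ in a closed ball of radius $R$. Almost everywhere on $\widetilde M$ we have
\[
\sum_\gamma|dp_\gamma|\leq\lambda\bigl(w+N(R)e^{-\lambda R}\bigr).
\]
Since $\lambda>\Ent(M)$, the term $N(R)e^{-\lambda R}$ tends to $0$ as $R\to\infty$. So, given $\epsilon>0$, we can fix $R$ with $\sum_\gamma|dp_\gamma|\leq(\lambda+\epsilon)w$ almost everywhere. For any random $E$ satisfying the assumption of Lemma~\ref{lemma:count}, every $n$-simplex $\tau$ then has
\begin{equation}
\label{equation:entropy}
\E\,\nu(\tau)\leq(\lambda+\epsilon)^n\vol(\tau).
\end{equation}

Next we turn $D_E$ into a map to singular chains. The space $\widetilde M$ is contractible and $\Gamma$ acts freely on tuples. So, by induction on $k$, we can assign to each $(\gamma_0,\dots,\gamma_k)\in\Gamma^{k+1}$ a singular $k$-simplex of $\widetilde M$, equivariantly and compatibly with taking faces.

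Almost surely $E$ is generic and is injective on each $S_\tau$. The chain $D_E(\tau)$ consists of subsets of $S_\tau$. Order each of them by increasing $E_\gamma$ and replace it with the corresponding singular simplex, taken with the sign given by the orientation. These orders are compatible with passing to subsets. We thus get an augmentation preserving chain map
\[
T_E\colon C_*(X)\to C_*^{\rm sing}(\widetilde M),\qquad|T_E(\tau)|_1\leq\nu(\tau).
\]
It satisfies $T_{\gamma E}(\gamma\tau)=\gamma T_E(\tau)$, where $(\gamma E)_s=E_{\gamma^{-1}s}$.

Consider a tower of covers. There are finitely many orbits of the finite sets $S_\tau$, and the subgroups $\Gamma_i$ are normal and nested with trivial intersection. So, for large $i$, each $S_\tau$ maps injectively to $\Gamma/\Gamma_i$. Let $E$ be constant on the cosets of $\Gamma_i$, with independent values of density $e^{-t}$ on different cosets. Then Lemma~\ref{lemma:count} applies, and $T_E$ is $\Gamma_i$-equivariant. It is an augmentation preserving map between two free $\Z\Gamma_i$-resolutions of $\Z$. Hence it is equivariantly chain homotopic to the inclusion of simplicial chains into singular chains. So it sends the simplicial fundamental cycle of $M_i$ to a singular fundamental cycle. By \eqref{equation:entropy}, for some outcome the norm of this cycle is at most $(\lambda+\epsilon)^n\vol(M_i)$. Letting $\epsilon\to0$ and $\lambda\to\Ent(M)$ proves the second inequality.

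For the first inequality, let all the $E_\gamma$ be independent, and let $\Omega=(0,\infty)^\Gamma$ carry their joint distribution. The chain $D_E(\tau)$ depends only on the coordinates of $E$ in $S_\tau$. Condition (1) of Lemma~\ref{lemma:count} for $\tau$ and its faces is open in these coordinates and has full measure. By homotopy invariance, $D_E(\tau)$ is locally constant where this condition holds. So $E\mapsto T_E(\tau)$ is measurable. It involves only finitely many singular simplices, and by \eqref{equation:count} its coefficients are integrable, in every dimension. Therefore the maps $T_E$ form a $\Gamma$-equivariant chain map
\[
T\colon C_*(X)\to L^1(\Omega;\Z)\otimes_\Z C_*^{\rm sing}(\widetilde M).
\]
The source is a free $\Z\Gamma$-resolution of $\Z$. The target is a resolution of $L^1(\Omega;\Z)$, because $\widetilde M$ is contractible. Both $T$ and $\tau\mapsto1\otimes\tau$ extend the inclusion of the constants, so they are equivariantly chain homotopic.

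Pass to coinvariants, and let $z$ be the simplicial fundamental cycle of $M$. We obtain
\[
T(z)=1\otimes z+\partial b,\qquad|T(z)|_1\leq(\lambda+\epsilon)^n\vol(M),
\]
where $b$ is a finite chain with coefficients in $L^1(\Omega;\Z)$. Truncating these coefficients gives a chain $b'$ with coefficients in $L^\infty(\Omega;\Z)$ and $|b-b'|_1<\epsilon$. The cycle $1\otimes z+\partial b'$ is admissible in the definition of $\|M\|_{\mathcal F}$, and its norm is at most $(\lambda+\epsilon)^n\vol(M)+(n+2)\epsilon$. It remains to let $\epsilon\to0$ and $\lambda\to\Ent(M)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:entropy}]
The Euler characteristic is the alternating sum of the $L^2$-Betti numbers. So the first claim follows from \eqref{equation:schmidt} and Theorem~\ref{theorem:entropy}. The second follows from Theorem~\ref{theorem:entropy} and Lemma~\ref{lemma:rank}(2) for the manifolds $M_i$. The left hand sides do not depend on the metric, which gives the last claim.
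\end{proof}

\section{Congruence covers of hyperbolic manifolds}
\label{section:examples}

The examples that show sharpness are classical, see \cite{bs1994} and \cite[Section 3.C]{gromov1996}. We recall them and check that they apply to our statements.

For every $n\geq2$ there is a closed oriented arithmetic hyperbolic $n$-manifold $M$ whose fundamental group $\Gamma$ embeds in some $GL_r(\Z)$ \cite{borel1963}. For $q\geq3$, let $\Gamma_q\subset\Gamma$ be the kernel of the reduction modulo $q$. Let $M_q$ be the corresponding cover and $V_q$ its volume. In this section the positive constants $c$ and $C$ depend on $M$ and the embedding, but not on $q$.

\begin{proposition}
\label{proposition:congruence}
We have $V_q\to\infty$, and $\sys(M_q)\geq c\log V_q$ for large $q$.
\end{proposition}

\begin{proof}
A nontrivial element of $\Gamma_q$ has an entry of absolute value at least $q-1$. So its word length in $\Gamma$ is at least $c\log q$. Since $\Gamma_q$ is normal, a closed geodesic of length $\ell$ in $M_q$ gives a nontrivial element of $\Gamma_q$ that moves a fixed base point of $\widetilde M$ by at most $\ell+2\operatorname{diam}M$. Its word length is at most $C(\ell+1)$. Hence $\sys(M_q)\geq c\log q$ for large $q$, which forces $V_q\to\infty$. Finally, $V_q\leq q^{r^2}\vol(M)$.
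\end{proof}

\begin{proposition}
Let $\sigma_q=\sigma([M_q])$. Then $\sigma_q\to\infty$, and for large $q$ the following holds.
\begin{enumerate}
\item Both $h([M_q])$ and $h_0([M_q])$ are at least $c\,\sigma_q\log^n(2+\sigma_q)$.
\item If $n$ is even, then $\max_kb_k(M_q;\R)\geq c\,\sigma_q\log^n(2+\sigma_q)$.
\item If $n=2$, then $\kappa(\Gamma_q)\geq c\,\sigma(\Gamma_q)\log^2(2+\sigma(\Gamma_q))$ and $\sigma(\Gamma_q)\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{proposition:congruence}, the ratio $V_q/\sys(M_q)^n$ is at most $CV_q/\log^nV_q$. This ratio bounds $\sigma_q$ from above, and for $n=2$ it also bounds $\sigma(\Gamma_q)$. So the right hand sides in (1)--(3) are at most a constant times $V_q$. It is enough to show that the left hand sides are at least $cV_q$.

Let $K$ be a finite $n$-dimensional simplicial complex with a map to $M_q$ that is nonzero on $H_n$. Straighten the map so that all simplices become geodesic. It is still nonzero on $H_n$, so it is surjective. The volumes of geodesic $n$-simplices have a finite supremum $v_n$. Hence $K$ has at least $V_q/v_n$ simplices of dimension $n$, which proves (1). The same argument proves (3), since by Hopf's theorem $H_2(K)\to H_2(\pi_1K)$ is surjective. For (2), the Gauss--Bonnet formula shows that $|\chi(M_q)|$ is a fixed positive multiple of $V_q$.

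The left hand sides tend to infinity, so $\sigma_q$ and $\sigma(\Gamma_q)$ do as well, by Theorems~\ref{theorem:height} and~\ref{theorem:groups}.
\end{proof}

The same manifolds limit any improvement of Theorem~\ref{theorem:entropy}. For a closed hyperbolic $n$-manifold, $\Ent(M)=n-1$ and $\|M\|_{\mathcal F}\geq\|M\|=\vol(M)/v_n$, where $v_n\leq\pi/(n-1)!$, see \cite{gromov1982,flps2016}. So the best constant in front of $\Ent(M)^n\vol(M)$ lies between
\[
\frac{(n-1)!}{\pi(n-1)^n}=e^{-n+o(n)}
\]
and $1$. We do not know its exact value.

\begin{thebibliography}{99}

\bibitem{ak2025} S.~Avvakumov and R.~Karasev. Tensor rank of the determinant and periodic triangulations of $\R^n$. arXiv:2509.22333, 2025.

\bibitem{bb2015} I.~Babenko and F.~Balacheff. Systolic volume of homology classes. \emph{Algebr. Geom. Topol.}, 15, 2015.

\bibitem{bbb2019} I.~Babenko, F.~Balacheff, and G.~Bulteau. Systolic geometry and simplicial complexity for groups. \emph{J. Reine Angew. Math.}, 757, 2019.

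\bibitem{bcg1991} G.~Besson, G.~Courtois, and S.~Gallot. Volume et entropie minimale des espaces localement sym\'etriques. \emph{Invent. Math.}, 103, 1991.

\bibitem{borel1963} A.~Borel. Compact Clifford--Klein forms of symmetric spaces. \emph{Topology}, 2, 1963.

\bibitem{bs2021} S.~Braun and R.~Sauer. Volume and macroscopic scalar curvature. \emph{Geom. Funct. Anal.}, 31, 2021.

\bibitem{bns2018} N.~Buchbinder, J.~Naor, and R.~Schwartz. Simplex partitioning via exponential clocks and the multiway-cut problem. \emph{SIAM J. Comput.}, 47, 2018.

\bibitem{bcp2022} T.~Budzinski, N.~Curien, and B.~Petri. On Cheeger constants of hyperbolic surfaces. arXiv:2207.00469, 2022.

\bibitem{bulteau2015} G.~Bulteau. Cycles g\'eom\'etriques r\'eguliers. \emph{Bull. Soc. Math. France}, 143, 2015.

\bibitem{bs1994} P.~Buser and P.~Sarnak. On the period matrix of a Riemann surface of large genus. \emph{Invent. Math.}, 117, 1994.

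\bibitem{federer1969} H.~Federer. \emph{Geometric Measure Theory}. Springer, 1969.

\bibitem{fmw2023} M.~Fraczyk, S.~Mellick, and A.~Wilkens. Poisson--Voronoi tessellations and fixed price in higher rank. arXiv:2307.01194, 2023.

\bibitem{flps2016} R.~Frigerio, C.~L\"oh, C.~Pagliantini, and R.~Sauer. Integral foliated simplicial volume of aspherical manifolds. \emph{Israel J. Math.}, 216, 2016.

\bibitem{gromov1982} M.~Gromov. Volume and bounded cohomology. \emph{Publ. Math. IH\'ES}, 56, 1982.

\bibitem{gromov1983} M.~Gromov. Filling Riemannian manifolds. \emph{J. Differential Geom.}, 18, 1983.

\bibitem{gromov1993} M.~Gromov. Asymptotic invariants of infinite groups. In \emph{Geometric Group Theory, Vol.~2}, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem{gromov1996} M.~Gromov. Systoles and intersystolic inequalities. In \emph{Actes de la Table Ronde de G\'eom\'etrie Diff\'erentielle (Luminy, 1992)}, S\'emin. Congr. 1, 1996.

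\bibitem{loeh2020} C.~L\"oh. \emph{Ergodic Theoretic Methods in Group Homology}. SpringerBriefs in Mathematics, 2020.

\bibitem{mpx2013} G.~L. Miller, R.~Peng, and S.~C. Xu. Parallel graph decompositions using random shifts. In \emph{Proc. SPAA}, 2013.

\bibitem{moller1989} J.~M{\o}ller. Random tessellations in $\R^d$. \emph{Adv. in Appl. Probab.}, 21, 1989.

\bibitem{rs2008} Y.~B. Rudyak and S.~Sabourau. Systolic invariants of groups and $2$-complexes via Grushko decomposition. \emph{Ann. Inst. Fourier}, 58, 2008.

\bibitem{sauer2009} R.~Sauer. Amenable covers, volume and $L^2$-Betti numbers of aspherical manifolds. \emph{J. Reine Angew. Math.}, 636, 2009.

\bibitem{sauer2016} R.~Sauer. Volume and homology growth of aspherical manifolds. \emph{Geom. Topol.}, 20, 2016.

\bibitem{schmidt2005} M.~Schmidt. \emph{$L^2$-Betti numbers of $\mathcal R$-spaces and the integral foliated simplicial volume}. PhD thesis, Universit\"at M\"unster, 2005.

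\end{thebibliography}

\end{document}
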